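\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bi}{{\bf i}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\PG}{PSL_2(\mathbb{C})}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wrt}{\operatorname{wr}}
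\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pt}{\operatorname{Pt}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\hh}{[[\hbar]]}

\title[Skein Modules at $4$th Roots of Unity]{Skein Modules of Three-Manifolds at $4$th Roots of Unity and Langlands Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that for every closed oriented three-manifold $M$ the Kauffman bracket skein module $K_{\pm\bi}(M)$ is isomorphic, as a vector space, to the unreduced coordinate ring of the entire $\PG$-character variety of $M$. The isomorphism deforms: over $\bC\hh$ the Kauffman bracket skein module at $\pm\bi e^{\hbar}$ is isomorphic to the $PSL_2$-skein module at $-e^{\hbar}$. It follows that the generic $SL_2$- and $PGL_2$-skein modules of $M$ have the same dimension. This is the rank one case of the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov.
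\end{abstract}

\maketitle

{\bf MSC2020 Classification}: 57K31

\section{Introduction}

The Kauffman bracket skein module $K_\zeta(M)$ of an oriented three-manifold is spanned by framed links, subject to local relations that depend on a parameter $\zeta$. It is the sum of submodules $K^x_\zeta(M)$ indexed by $x\in H_1(M;\bZ_2)$. At $\zeta=-1$ it is the ring of $SL_2(\bC)$-characters of $\pi_1(M)$ \cite{Bu,PS}. Frohman, Kania-Bartoszynska and L\^e \cite{FKL} put an algebra structure on $K^0_{\pm\bi}(M)$. They proved that if $H_1(M;\bZ)$ has no $2$-torsion, then this algebra is the ring of those $\PG$-characters that lift to $SL_2(\bC)$. Their proof builds on March\'e's theorem for surfaces \cite{Ma}, and it also gives $K^0_{\bi\zeta}(M)\cong K^0_\zeta(M)$ under the same hypothesis.

To go further we use the modules $K_\zeta^{x,w}(M)$ of degree $x$ that are twisted by a class $w\in H^2(M;\bZ_2)$, as in \cite{Jo}. The case $w=0$ is $K^x_\zeta(M)$. Let $c\in H^2(M;\bZ_2)$ be the class whose value on a closed embedded surface is its Euler characteristic. {\bf Theorem \ref{twist}} gives an isomorphism
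\be\label{U} K^{x,w}_{\bi\zeta}(M)\cong K_\zeta^{x,\,w+x+c}(M) \ee
for every compact $M$ and every $\zeta$. Here $x$ is regarded as a cohomology class by Poincar\'e duality. {\bf Theorem \ref{shift}} gives a second isomorphism, for closed $M$ and over $\bC\hh$,
\be\label{T} K^{x,w}_{-e^\hbar}(M)\cong K_{-e^\hbar}^{x+w+c,\,w}(M). \ee

Write $\cX_w(M)$ for the unreduced ring of $\PG$-characters whose obstruction to lifting is $w$, and $K^{\ad}_\zeta(M)$ for the skein module of the adjoint group $PSL_2=PGL_2$. Our main result combines the two isomorphisms.

\medskip
{\bf Theorem \ref{main}} {\em For every closed oriented three-manifold $M$ there is an isomorphism of $\bC\hh$-modules
\[ K_{\pm\bi e^\hbar}(M)\cong K^{\ad}_{-e^\hbar}(M). \]
At $\hbar=0$ it identifies $K^x_{\pm\bi}(M)$ with $\cX_{x+c}(M)$ for every $x$.}
\medskip

No completion of the skein modules is involved, so $\hbar$ can be inverted.

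\medskip
{\bf Theorem \ref{langlands}} {\em If $M$ is closed and $\zeta$ is transcendental, then
\[ \dim K_\zeta^{x,w}(M)=\dim K_\zeta^{w,x}(M) \]
for all $x$ and $w$, and $\dim K_\zeta(M)=\dim K^{\ad}_\zeta(M)$.}
\medskip

The last equality is the case $G=SL_2$ of the conjecture of Ben-Zvi, Gunningham, Jordan and Safronov \cite[Conjecture 1.1]{Jo} that Langlands dual groups have generic skein modules of equal dimension. The evidence in \cite{Jo} consists of special families of manifolds for which both sides can be computed. We make no claim about groups of higher rank.

The closest earlier work is by Detcherry \cite{De}, who reports that Belletti found the same result independently. For closed $M$ he introduces the class $c$, and identifies $K^x_{\pm\bi}(M)$ with an isotypic component of a twisted $SL_2(\bC)$-character ring. This amounts to the case $\zeta=-1$, $w=0$ of (\ref{U}), and our proof of (\ref{U}) uses the same renormalization of links in a surgery diagram. He deduces that $\dim K_{\pm\bi}(M)$ is at least the number of $\PG$-characters. Theorem \ref{main} replaces the isotypic component by the ring $\cX_{x+c}(M)$ itself, and extends the identification to all orders in $\hbar$. Sikora \cite{Si} had earlier studied $K_{\pm\bi}(M)$ for submanifolds of rational homology spheres.

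The principal new step is (\ref{T}). It is suggested by a fact from gauge theory (compare \cite{BrD}): twisting a flat connection with obstruction class $w$ by $a\in H^1(M;\bZ_2)$ shifts its Chern--Simons invariant by $\frac12\langle w\cup a+a^3,[M]\rangle$. One would therefore like to split the skein module according to Chern--Simons invariants. The $\hbar$-adic completion is governed by the character stack \cite{GS}, but in general it only gives a lower bound for the generic dimension. We show that the uncompleted module splits along the connected components of a projective variety, which includes solutions at infinity. We then extend the Chern--Simons obstruction to that variety.

Sections \ref{charvar} and \ref{skein} set up character varieties and twisted skein modules. Section \ref{marche} proves (\ref{U}). Section \ref{ptolemy} establishes the Chern--Simons obstruction for approximate solutions of the Ptolemy equations. Section \ref{diffop} presents the skein module by differential operators. Section \ref{iso} proves (\ref{T}) and the two theorems above, and ends with an example showing that the theorem of \cite{FKL} fails if its hypothesis is simply dropped.

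\section{$\PG$-Character Varieties}\label{charvar}

All three-manifolds are connected and oriented, and $M$ is compact. We put $G=SL_2(\bC)$. Let $\bar x\in H^2(M;\bZ_2)$ denote the Poincar\'e dual of the image of $x\in H_1(M;\bZ_2)$ in $H_1(M,\partial M;\bZ_2)$. When $M$ is closed we do not distinguish $x$ from $\bar x$.

The obstruction to lifting a representation to $G$ is a locally constant function from the scheme $\Hom(\pi_1(M),\PG)$ to $H^2(M;\bZ_2)$. Let $\cX_w(M)$ be the ring of conjugation invariant functions on the open and closed subscheme where it equals $w$. Then $\bigoplus_w\cX_w(M)$ is the unreduced coordinate ring of the $\PG$-character variety, and $\cX_0(M)$ is the ring considered in \cite{FKL}.

Let $W\subset M$ be a properly embedded $1$-manifold dual to $w$. Let $R_W$ be the scheme of representations $\pi_1(M-W)\to G$ that send every meridian of $W$ to $-Id$. A $\PG$-representation of $\pi_1(M)$ lifts to a point of $R_W$ exactly when its obstruction class is $w$. The lifts form a torsor under $H^1(M;\bZ_2)$. Since $G\to\PG$ is \'etale, the same is true for schemes, so
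\be\label{Xw} \cX_w(M)=\bC[R_W]^{G\times H^1(M;\bZ_2)}. \ee

If $M$ is closed, the function $a\mapsto\langle a^3,[M]\rangle$ on $H^1(M;\bZ_2)$ is additive, because $a^2b+ab^2=Sq^1(ab)=0$.

\begin{definition}
For closed $M$, the class $c=c(M)\in H^2(M;\bZ_2)$ is defined by $c\cup a=a^3$ for all $a\in H^1(M;\bZ_2)$. If $M$ has boundary, $c(M)$ is the restriction of the class of its double.
\end{definition}

If a closed surface $F$ is dual to $a$, then $a|_F=w_1(F)$. Hence $\langle c,[F]\rangle=\chi(F)$ modulo $2$. When $\chi(F)$ is odd, the element of order two in $H_1(F;\bZ)$ has odd intersection number with $F$ in $M$. Therefore $c=0$ unless $H_1(M;\bZ)$ has a direct summand $\bZ_2$.

\section{Twisted Kauffman bracket skein modules}\label{skein}

This section defines the twisted modules and relates them to $\PG$. Let $R$ be a commutative ring and $\zeta\in R$ a unit. The Kauffman bracket relations are
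\be\label{kauffman} L_\times=\zeta L_0+\zeta^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(\zeta^2+\zeta^{-2})L. \ee

\begin{definition}
Let $W\subset M$ be a properly embedded $1$-manifold. The {\bf twisted skein module} $K_\zeta(M,W)$ is the $R$-module spanned by isotopy classes of framed links in $M-W$, modulo (\ref{kauffman}) and the relation that passing a strand through $W$ multiplies a link by $-1$.
\end{definition}

This module is graded by $H_1(M;\bZ_2)$. A class $a\in H^1(M;\bZ_2)$ acts on the part of degree $x$ by $(-1)^{a(x)}$. If $W_0$ and $W_1$ cobound a mod $2$ chain $C$ relative to $\partial M$, then $L\mapsto(-1)^{L\cdot C}L$ is a graded isomorphism between their twisted modules. So we write $K^{x,w}_\zeta(M)$ for the part of degree $x$, where $w$ is dual to $W$. The construction commutes with change of the coefficient ring.

We use two standard consequences of general position \cite{HP,Wa}. They hold as well for relative skein modules and for the skein modules of any ribbon category.

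\begin{fact}\label{cut}
Let $H$ be a union of balls and $1$-handles. Take the direct sum, over all choices of the number $n_e$ of strands in each handle $e$, of the tensor product of the relative skein modules of the balls. Then $K_\zeta(H)$ is the quotient of this sum by the relation that a tangle in a handle may be pushed into the ball at either end.
\end{fact}

\begin{fact}\label{slides}
Let $M$ be closed, and let $H$ be one side of a Heegaard splitting, disjoint from $W$. Then $K_\zeta(H)\to K_\zeta(M,W)$ is onto. Its kernel is spanned by {\bf handle-slides} $L-(-1)^kL'$. Here $L$ and $L'$ lie in a collar of $\partial H$, and $L'$ results from sliding a strand of $L$ across a disk in the other handlebody that meets $W$ in $k$ points.
\end{fact}

Disjoint union makes $K_{-1}(M,W)$ a commutative algebra. The next statement is the twisted form of the theorem of \cite{Bu,PS}; see also \cite{De}.

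\begin{prop}\label{classical}
Over $\bC$, the algebra $K^{0,w}_{-1}(M)$ is isomorphic to $\cX_w(M)$.
\end{prop}

\begin{proof}
By \cite{Bu,PS}, $K_{-1}(M-W)$ is the ring of invariant functions on $\Hom(\pi_1(M-W),G)$, a knot being sent to minus its trace. Thus $K_{-1}(M,W)$ is the quotient of this ring by the ideal generated by the functions $\Tr\rho(\gamma\mu)+\Tr\rho(\gamma)$, where $\mu$ is a meridian.

By averaging, the invariant part of the ideal of $R_W$ is spanned by the functions $\Tr(F\cdot(\rho(\mu)+Id))$ with $F$ an equivariant matrix valued function. Every such $F$ is a combination of the matrices $\rho(\gamma)$ with invariant coefficients \cite{Pr}. So the two ideals agree, and $K_{-1}(M,W)=\bC[R_W]^G$. Now apply (\ref{Xw}).
\end{proof}

Suppose that $R$ contains $\mathbb Q$ and that all nonzero quantum integers are invertible in $R$. This holds for transcendental $\zeta$ in a field, and for $\zeta=-e^\hbar$ in $\bC\hh$. The {\bf $PSL_2$-skein module} $K^{\ad}_\zeta(M)$ is the skein module of the ribbon category of representations of quantum $\mathfrak{sl}_2$ with even weights. Each such representation is a summand of a sum of even tensor powers of the defining one. So $K^{\ad}_\zeta(M)$ may be defined using ribbon graphs whose edges are even bunches of parallel strands and whose coupons are Temperley--Lieb morphisms. The idea of assembling it from twisted modules comes from \cite{Jo}. We include a proof.

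\begin{prop}\label{adjoint}
For closed $M$ and such $\zeta$, we have $K^{\ad}_\zeta(M)\cong\bigoplus_wK^{0,w}_\zeta(M)$.
\end{prop}

\begin{proof}
Choose a wedge of circles $\gamma_1,\dots,\gamma_g$ whose exterior $H$ is a handlebody. Let $Q$ be the quotient of $K_\zeta(H)$ in which two adjacent parallel strands may pass together through any $\gamma_j$. It is graded by $H_1(H;\bZ_2)$.

In Fact \ref{cut}, the part of $K_\zeta(H)$ of degree zero is the part where all $n_e$ are even, and this is the presentation of $K^{\ad}_\zeta(H)$. The same applies to tangles in $H$ whose endpoints form even bunches. Hence the handle-slides for $K^{\ad}_\zeta$ span exactly the relations of degree zero that define $Q$. Thus $K^{\ad}_\zeta(M)=Q^0$.

Let $s_j:Q\to Q$ adjoin a small meridian of $\gamma_j$ and divide by $-\zeta^2-\zeta^{-2}$. These operators commute. Passing two meridians through $\gamma_j$ together shows that $s_j^2=1$. Passing a meridian through $\gamma_j$ together with a strand of $L$ shows that $s_jL$ is the result of passing that strand alone. So $C=\bZ_2^g$ acts on $Q$. By Fact \ref{slides}, the eigenspace of a character $\epsilon$ of $C$ is $K_\zeta(M,W_\epsilon)$, where $W_\epsilon$ consists of the $\gamma_j$ with $\epsilon(s_j)=-1$, pulled apart.

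The action shifts degrees by a map $\partial:C\to H_1(H;\bZ_2)$ with kernel $H_2(M;\bZ_2)$ and cokernel $H_1(M;\bZ_2)$. The restriction of $\epsilon$ to the kernel is the class $w$ dual to $W_\epsilon$. The representation $\bigoplus_{y\in\partial C}Q^y$ of $C$ is induced from the representation $Q^0$ of the kernel. Its $\epsilon$-eigenspace $K^{0,w}_\zeta(M)$ is therefore isomorphic to the $w$-eigenspace of $Q^0$. Sum over $w$.
\end{proof}

\section{Extending a theorem of March\'e}\label{marche}

In this section $M$ may have boundary, and $\bi$ is any square root of $-1$ in $R$. For disjoint links that are null-homologous modulo $2$, let $\lk_2$ denote the mod $2$ linking number in $M$. The product of \cite{FKL} on $K^0_{\pm\bi}(M)$ is $L\cdot L'=(-1)^{\lk_2(L,L')}L\sqcup L'$.

\begin{lemma}\label{theta}
Let $x\in H_1(M;\bZ_2)$. There is a $1$-manifold $W'$ dual to $\bar x+c$, and an isotopy invariant $\theta(L)\in\{\pm1,\pm\bi\}$ of framed links in $M-W'$ of class $x$, with the following properties.
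\begin{enumerate}
\item $\theta(L_\times)=\bi\,\theta(L_0)=-\bi\,\theta(L_\infty)$, and $\theta(L\sqcup\bigcirc)=-\theta(L)$.
\item Passing a strand through $W'$ changes the sign of $\theta$.
\item If $x=0$, then $\theta(\emptyset)=1$ and $\theta(L\sqcup L')=(-1)^{\lk_2(L,L')}\theta(L)\theta(L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the data restrict from the double, so we may assume $M$ is closed.

For a framed link $L\subset S^3$, let $|L|$ be the number of components and $\wrt(L)$ the sum of the entries of its linking matrix. Modulo $4$ this sum does not depend on orientations. Following \cite{Ma,FKL}, put $\theta_0(L)=(-1)^{|L|}(-\bi)^{\wrt(L)}$.

We check (1) for $\theta_0$. The second identity is clear. The oriented smoothing of a crossing changes $|L|$ by one and removes that crossing from the writhe. This gives $\theta_0(L_\times)=\bi\,\theta_0(L_0)$ if the crossing is positive, and $\theta_0(L_\times)=-\bi\,\theta_0(L_\infty)$ if it is negative. When the two strands belong to different components, both signs can be arranged. Otherwise the two arcs of the oriented smoothing belong to different components. After reversing one of them, an oriented saddle move produces the other smoothing. Hence $\theta_0(L_0)=-\theta_0(L_\infty)$, which supplies the missing identity.

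Present $M$ as surgery on an oriented framed link $J_1\cup\dots\cup J_r$ with linking matrix $B$ and exterior $X$. For a link $L\subset X$ put $v(L)=(\lk(L,J_j))_j$ modulo $2$. The groups $H_1(M;\bZ_2)$ and $H^1(M;\bZ_2)$ are the cokernel and the kernel of $B$ modulo $2$. If $z\in\bZ^r$ represents $a\in H^1(M;\bZ_2)$, then
\be\label{cube} \langle a^3,[M]\rangle=\tfrac12z^TBz \pmod 2. \ee
Indeed, on $X$ the class $a$ lifts to the integral class $\sum z_j\lk(\,\cdot\,,J_j)$, which has the value $(Bz)_j$ on the boundary of the $j$th surgery disk. So $a^2=Sq^1a$ is dual to $\sum\frac12(Bz)_j\mu_j$, where $\mu_j$ is the meridian of $J_j$.

Choose a link $W'\subset X$ of class $x+c$, and a vector $v_0$ representing $x$. Take $v_0=0$ if $x=0$. Given $L\subset X-W'$ of class $x$, choose $y\in\bZ^r$ with $v(L)+By\equiv v_0$ modulo $2$, and put
\be \theta(L)=\theta_0(L)\,(-\bi)^{2y\cdot v(L)+y^TBy}\,(-1)^{\lk(L,W')+y\cdot v(W')}. \ee
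Replacing $y$ by $y+z$, where $z$ represents $a$, multiplies this by $-1$ to the power
\[ z\cdot v_0+\tfrac12z^TBz+z\cdot v(W')\equiv a(x)+a(c)+a(x+c)\equiv0. \]
So $\theta(L)$ does not depend on $y$.

Sliding a strand over $J_j$ preserves $|L|$. It adds $2v_j(L)+B_{jj}$ to $\wrt(L)$ modulo $4$. It adds $Be_j$ to $v(L)$ and $v_j(W')$ to $\lk(L,W')$ modulo $2$. If $y$ is replaced by $y-e_j$ at the same time, then $\wrt(L)+2y\cdot v(L)+y^TBy$ is unchanged modulo $4$, and the last exponent is unchanged modulo $2$. Thus $\theta$ is an isotopy invariant in $M-W'$.

The links in a skein relation have the same ratio $\theta/\theta_0$, which proves (1). Property (2) is clear. For (3), let $y,y'$ be the vectors chosen for $L,L'$, and use $y+y'$ for their union. The ratio $\theta(L\sqcup L')/\theta(L)\theta(L')$ is $-1$ to the power $\lk(L,L')+y\cdot v(L')$. This is $\lk_2(L,L')$, because $L$ together with $y_j$ surgery curves on each $J_j$ bounds modulo $2$ in $X$, and those curves bound disks outside $X$.
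\end{proof}

\begin{theorem}\label{twist}
For every compact oriented three-manifold $M$, every unit $\zeta\in R$, and all $x$ and $w$, the map $L\mapsto\theta(L)L$ is an isomorphism
\[ K^{x,w}_{\bi\zeta}(M)\longrightarrow K^{x,\,w+\bar x+c}_\zeta(M). \]
\end{theorem}

\begin{proof}
Choose $W$ dual to $w$ and disjoint from $W'$. The two modules are the parts of degree $x$ of $K_{\bi\zeta}(M,W)$ and $K_\zeta(M,W\cup W')$. Both are spanned by links in $M-(W\cup W')$. Passing through $W'$ contributes $+1$ in the first and $-1$ in the second. By Lemma \ref{theta}, the rescaling carries each defining relation of the first module to a unit multiple of the corresponding relation of the second.
\end{proof}

\begin{cor}\label{algebra}
For every compact oriented three-manifold, the complex algebra $K^0_{\pm\bi}(M)$ is isomorphic to $\cX_c(M)$. In particular, the conclusion of \cite{FKL} holds whenever $M$ contains no closed surface of odd Euler characteristic.
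\end{cor}

\begin{proof}
Take $\zeta=-1$ and $x=w=0$, with either square root of $-1$. The isomorphism is multiplicative by Lemma \ref{theta}(3). Apply Proposition \ref{classical}.
\end{proof}

\section{Approximate Ptolemy assignments}\label{ptolemy}

From now on $M$ is closed and $w$ is fixed. Choose a simplicial triangulation of $M$ with ordered vertices and edge set $E$. Choose a cocycle $\omega$ representing $w$, with values written as $0$ and $1$. Label the vertices of each tetrahedron $\tau$ by $0,1,2,3$ in increasing order. Let $o_\tau=\pm1$ be its coefficient in the fundamental cycle, and put
\[ \alpha_\tau=\omega_{012}+\omega_{123},\qquad\beta_\tau=\omega_{012}+\omega_{013}. \]
Let $\cZ$ be the group of simplicial $1$-cocycles with values in $\bZ_2$. Define a homomorphism $\sigma:\cZ\to\bZ_2$ by
\[ \sigma(a)=\langle w\cup a+a^3,[M]\rangle=a(w+c). \]

For $z\in(\bC^*)^E$ put
\be\label{ptau} p_\tau(z)=(p_0,p_1,p_2)=\big(-z_{02}z_{13},\ (-1)^{\alpha_\tau}z_{01}z_{23},\ (-1)^{\beta_\tau}z_{03}z_{12}\big). \ee
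The equations $p_0+p_1+p_2=0$ are the Ptolemy equations with obstruction cocycle $\omega$ \cite{GTZ}. Using the Hermitian norm, define
\[ \Omega_\varepsilon=\{z\in(\bC^*)^E:\ |p_0+p_1+p_2|<\varepsilon\|p_\tau(z)\|\text{ for all }\tau\}. \]
A cocycle $a\in\cZ$ acts by $z_e\mapsto(-1)^{a_e}z_e$. It multiplies each vector $p_\tau$ by a sign, so it preserves $\Omega_\varepsilon$.

\begin{prop}\label{CS}
If for every $\varepsilon>0$ the cocycle $a$ preserves a connected component of $\Omega_\varepsilon$, then $\sigma(a)=0$.
\end{prop}

The proof uses the following classical property of the monodromy of the dilogarithm. For continuous functions $f,g:[0,1]\to\bC$ of bounded variation, write $\Delta f=f(1)-f(0)$ and
\[ \cI(f,g)=\int f\,dg-g(0)\Delta f. \]

\begin{lemma}\label{dilog}
If $e^f+e^g=1$ and $e^f$ is a closed loop, then $\cI(f,g)\in(2\pi\bi)^2\bZ$.
\end{lemma}

\begin{proof}
Modulo $(2\pi\bi)^2\bZ$, the number $\cI(f,g)$ does not depend on the branches of the logarithms. It is additive under concatenation, and invariant under based homotopy of the loop $e^f$ in $\bC-\{0,1\}$. For a standard loop around $0$ it equals $-\int g\,df$, which is $\pm2\pi\bi$ times a logarithm of $1$ by the residue theorem. For a standard loop around $1$ it equals $\int f\,dg$, which has the same form.
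\end{proof}

\begin{proof}[Proof of Proposition \ref{CS}]
{\em A family of paths.} Apply Hardt's semialgebraic triviality theorem \cite[Theorem 9.3.2]{BCR} to the family $\Omega_\varepsilon$. It gives $\varepsilon_0<\frac12$ and homeomorphisms $h_\varepsilon:\Omega_{\varepsilon_0}\to\Omega_\varepsilon$ for $0<\varepsilon\le\varepsilon_0$, with $h_{\varepsilon_0}=Id$. These maps and their inverses are jointly continuous and semialgebraic.

Choose a semialgebraic path in $\Omega_{\varepsilon_0}$ from some $z$ to $az$. Prolong it by $\varepsilon'\mapsto h_{\varepsilon'}^{-1}(a\,h_{\varepsilon'}(z))$, with $\varepsilon'$ decreasing from $\varepsilon_0$ to $\varepsilon$, and then apply $h_\varepsilon$. We obtain paths $z^\varepsilon:[0,1]\to\Omega_\varepsilon$ with $z^\varepsilon(1)=az^\varepsilon(0)$, which are continuous and semialgebraic in $(\varepsilon,s)$.

Let $F(\varepsilon,s)$ be any continuous semialgebraic function with values in $\bC^*$. Then $\max_s|F|^{\pm1}$ grows at most polynomially in $1/\varepsilon$. Also $[0,1]$ splits into a bounded number of intervals on which $|F|$ and the two coordinates of $F/|F|$ are monotone in $s$. So the total variation of $\log F(\varepsilon,\cdot)$ is $O(\log(1/\varepsilon))$. This applies to every logarithm below.

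\smallskip
{\em A congruence.} Let $\ell_e$ be a continuous logarithm of the coordinate $z^\varepsilon_e$. For each $\tau$ put
\[ u=\ell_{01}+\ell_{23}-\ell_{02}-\ell_{13},\qquad v=\ell_{03}+\ell_{12}-\ell_{02}-\ell_{13}. \]
Regard these for a moment as linear forms on $\bC^E$. Expansion gives
\[ u\wedge v=\nu_{123}-\nu_{023}+\nu_{013}-\nu_{012},\qquad
\nu_{ijk}=\ell_{ij}\wedge\ell_{ik}+\ell_{ik}\wedge\ell_{jk}+\ell_{jk}\wedge\ell_{ij}. \]
Since $M$ is closed, this yields the Neumann--Zagier relation \cite{NZ}
\be\label{NZ} \sum_\tau o_\tau\,u\wedge v=0. \ee

We have $\Delta\ell=\pi\bi\,\tilde a$, where $\tilde a$ is an integral cochain reducing to $a$. The integral cocycle $b=\frac12\delta\tilde a$ reduces to a representative of $Sq^1a=a^2$. Then $\Delta u=2\pi\bi m$ and $\Delta v=2\pi\bi n$, where
\be\label{mn} m=b_{012}+b_{123}-\tilde a_{12},\qquad n=b_{012}-b_{013}. \ee
Integration by parts gives
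\[ 2\,\cI(u,v)=\int(u\,dv-v\,du)+\big(u(0)\Delta v-v(0)\Delta u\big)+\Delta u\,\Delta v. \]
By (\ref{NZ}) the first two terms cancel in the signed sum over $\tau$. Hence
\be\label{sumI} \sum_\tau o_\tau\,\cI(u,v)=\tfrac12(2\pi\bi)^2\sum_\tau o_\tau\,mn. \ee

Next we correct each $p_\tau$ to an exact solution. For $j=0,1,2$ put
\[ \rho_j=1-\bar p_j(p_0+p_1+p_2)/\|p_\tau\|^2. \]
Then $|\rho_j-1|<\varepsilon$ and $\sum_j\rho_jp_j=0$. Also $\rho_j$ has the same value at both ends of the path. Using principal logarithms, set
\[ \phi=\pi\bi\alpha_\tau+\log\rho_1-\log\rho_0,\qquad\psi=\pi\bi\beta_\tau+\log\rho_2-\log\rho_0. \]
Then $e^{u+\phi}+e^{v+\psi}=1$ and $\Delta\phi=\Delta\psi=0$. Therefore
\begin{align*}
\cI(u+\phi,v+\psi)-\cI(u,v)&=\int\phi\,d(v+\psi)-\int\psi\,du\\
&=\tfrac12(2\pi\bi)^2(\alpha_\tau n-\beta_\tau m)+O\big(\varepsilon\log(1/\varepsilon)\big).
\end{align*}
By Lemma \ref{dilog} and (\ref{sumI}), the distance from $\frac12\sum o_\tau(mn+\alpha_\tau n-\beta_\tau m)$ to $\bZ$ tends to zero with $\varepsilon$. For small $\varepsilon$ we conclude that
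\be\label{parity} \sum_\tau(mn+\alpha_\tau n+\beta_\tau m)\equiv0\pmod2. \ee

\smallskip
{\em Evaluation of the sum.} For a $2$-cochain $y$, write $y_k$ for its value on the face of $\tau$ opposite the vertex $k$. Put $y=b+\omega$ modulo $2$. By (\ref{mn}), the summand in (\ref{parity}) is congruent to
\[ (b_0+b_3)(b_2+b_3)+\big[(\omega_0+\omega_3)(b_2+b_3)+(\omega_2+\omega_3)(b_0+b_3)\big]+a_{12}(y_2+y_3). \]
Since $b_0+b_2=b_1+b_3$ in $\bZ$, the first term is congruent to $b_0b_2+b_1b_3$, and hence to $\sum_k\binom{b_k}{2}$. The cocycle conditions show that the bracket is congruent to $\sum_k\omega_kb_k$. They also show that the last term is $y_{012}a_{23}+\sum_k\kappa_k$, where $\kappa$ is the cochain $\kappa_{ijl}=y_{ijl}a_{jl}$.

Each of the three sums over $k$ cancels in (\ref{parity}), because every triangle lies in two tetrahedra. What remains is $\langle(b+\omega)\cup a,[M]\rangle=\sigma(a)$.
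\end{proof}

\section{Skein relations as differential operators}\label{diffop}

In this section and the next, skein modules have coefficients in $\bC\hh$ and parameter $\zeta=-e^\hbar$ unless another value is shown. We describe skeins as functions of lattice connections. For related descriptions see \cite{BFK,LS}.

Let $V=\bC^2$ and $\fg=\mathfrak{sl}_2$. Regard each $G$-module as a super vector space, with parity given by the action of $-Id$. All permutations of tensor factors and all contractions follow the Koszul sign rule. This convention accounts for the sign of $\zeta$. The next fact combines the usual tangle functor of quantum $\mathfrak{sl}_2$, Schur--Weyl duality, and Drinfeld's equivalence \cite{Dr}; see \cite[Chapters XIX, XX]{Ka}.

\begin{fact}\label{drinfeld}
To each framed tangle in a cube, with $m$ parenthesized endpoints at the bottom and $n$ at the top, one can assign an element $\cF$ of $\Hom_G(V^{\otimes m},V^{\otimes n})\hh$ so that the following hold.
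\begin{enumerate}
\item $\cF$ takes stacking to composition and juxtaposition to tensor product.
\item There are invariant elements $\Phi\in U(\fg)^{\otimes3}\hh$ and $\mathsf R\in U(\fg)^{\otimes2}\hh$, both congruent to $1$ modulo $\hbar$, with the following property. Reparenthesizing three bunches of strands acts by $\Phi^{\pm1}$. Crossing two bunches acts by $\mathsf R^{\pm1}$ followed by the interchange of the factors.
\item $\cF$ satisfies (\ref{kauffman}), and identifies the relative skein module of the cube with $\Hom_G(V^{\otimes m},V^{\otimes n})\hh$.
\end{enumerate}
\end{fact}

Let $\cO=\bC[G^E]$ and $\cO_\hbar=\cO\otimes\bC\hh$. Tensor products here are algebraic, not completed. Let $\cO_e$ be the span of the four entries of the matrix $g_e$. The gauge group $\cG$ is the product of one copy of $G$ for each vertex. It acts by $g_{ij}\mapsto\gamma_ig_{ij}\gamma_j^{-1}$, for $i<j$.

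The Lie algebra $\fh=\fg^E\oplus\fg^E$ acts on $\cO$ by left and right invariant vector fields, and this action is locally finite. Let $U=U(\fh)$. Then
\[ \cD=\cO\otimes U\hh \]
is a ring under the rule $\eta f=f\eta+\eta(f)$ for $\eta\in\fh$ and $f\in\cO$. It acts on $\cO_\hbar$. The group $\cZ$ acts on $\cO$ and on $\cD$ through $g_e\mapsto(-1)^{a_e}g_e$.

Let $H$ be a regular neighborhood of the $1$-skeleton. Write it as a union of cubes, one for each vertex, and $1$-handles. The handle of the edge $ij$ runs from the top of the cube $j$ to the bottom of the cube $i$. Let ${\bf p}$ be a finite set of further marked points on the tops of the cubes, and let $V_{\bf p}$ be the corresponding tensor product of copies of $V$. The group $\cG$ acts on each copy through its vertex.

Given a tangle in $H$ with endpoints ${\bf p}$, arrange that it runs through each handle $e$ as a bunch of $n_e$ parallel strands. Parenthesize each bunch in the same way at both ends, and use a fixed parenthesization of the bunches and marked points on each face. Apply $\cF$ in each cube, insert $g_e^{\otimes n_e}$ in each handle, and contract. Call the result $\Theta$.

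\begin{lemma}\label{Theta}
The map $\Theta$ is an isomorphism from the skein module of $H$ relative to ${\bf p}$ onto $(\cO_\hbar\otimes V_{\bf p})^\cG$.
\end{lemma}

\begin{proof}
By Facts \ref{cut} and \ref{drinfeld}, the skein module is the quotient of
\[ \bigoplus_{(n_e)}\Big(\bigotimes_e\End(V^{\otimes n_e})\otimes V_{\bf p}\Big)^\cG\otimes\bC\hh \]
by the relations $\varphi X=X\varphi$ in each factor. Here $\varphi$ is a $G$-map between tensor powers of $V$, and $X$ is a linear map in the other direction. Every irreducible $G$-module occurs in a tensor power of $V$. So by the Peter--Weyl theorem, contraction with $g^{\otimes n}$ identifies the quotient of $\bigoplus_n\End(V^{\otimes n})$ by these relations with $\bC[G]$. Taking $\cG$-invariants is exact, and the lemma follows.
\end{proof}

Let $H'\subset H$ be a thinner copy of $H$.

\begin{lemma}\label{operator}
Let $Y$ be a framed tangle in the collar $H-H'$, with endpoints ${\bf p}$ on $\partial H'$, that runs $m_e$ times through the handle $e$. There is a $\cG$-invariant element
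\[ r_Y\in\Big(\prod_e\cO_e^{m_e}\Big)\otimes U\hh\otimes V_{\bf p}^* \]
such that $\Theta(Y\cup T)=r_Y\Theta(T)$ for every skein $T$ in $H'$ with endpoints ${\bf p}$. Modulo $\hbar$, the element $r_Y$ is the $V^*_{\bf p}$-valued function on $G^E$ obtained by contracting the $g_e$ along the strands of $Y$.
\end{lemma}

\begin{proof}
Arrange that in each handle the strands of $Y$ are parallel and lie to the right of $H'$. In the cube of a vertex $k$, the union $Y\cup T$ then has the form $Y_k^+\circ(T_k\otimes1)\circ Y_k^-$, where $T_k$ is the part of $T$ in the thinner cube. The bunches of $T$ run monotonically through $Y_k^\pm$. So $Y_k^\pm$ is a composition of reparenthesizations, crossings, and cups and caps on strands of $Y$. This composition does not depend on $T$.

By Fact \ref{drinfeld}, $\cF(Y^\pm_k)$ is given, up to a fixed permutation of factors, by an invariant power series that does not depend on $T$. Its coefficients have one tensor factor in $U(\fg)$ for each bunch of $T$, and one factor that is a linear map between the tensor powers of $V$ belonging to $Y$.

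Now contract. An element of $U(\fg)$ that acts on a bunch just before or just after $g_e^{\otimes n_e}$ becomes a left or right invariant differential operator applied to $\Theta(T)$. The strands of $Y$ contribute matrix entries of $g_e^{\otimes m_e}$. This defines $r_Y$. It is invariant because it is a contraction of invariant tensors. Its reduction modulo $\hbar$ is found by setting $\Phi=\mathsf R=1$.
\end{proof}

Choose a link $W\subset M-H$ that meets each triangle transversely in the number of points prescribed by $\omega$. Put $\cK=K_{-e^\hbar}(M,W)$. Let $\pi:\cO_\hbar\to\cK$ be the Reynolds projection onto $\cG$-invariants, followed by $\Theta^{-1}$ and the map induced by inclusion. It is onto and $\cZ$-equivariant. Therefore
\[ I=\{r\in\cD:\ \pi(r\,\cO_\hbar)=0\} \]
is a $\cZ$-stable right ideal of $\cD$.

For a tetrahedron $\tau$ define
\[ \cP_\tau=\bC+\cO_{01}\cO_{23}+\cO_{02}\cO_{13}+\cO_{03}\cO_{12}. \]
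For vectors $\xi=(\xi_0,\dots,\xi_3)$ in $V$ write $[ij]=\det(\xi_i,g_{ij}\xi_j)$, and put
\[ \Pt_\tau(\xi)=(-1)^{\alpha_\tau}[01][23]-[02][13]+(-1)^{\beta_\tau}[03][12]\in\cP_\tau. \]

\begin{prop}\label{presentation}
The map $\pi$ induces an isomorphism
\[ (\cD/I)\otimes_\cD\cO_\hbar=\cO_\hbar/I\cO_\hbar\cong\cK. \]
For every $\tau$ and $\xi$, the ideal $I$ contains an element of $\cP_\tau\otimes U\hh$ that is congruent to $\Pt_\tau(\xi)$ modulo $\hbar$.
\end{prop}

\begin{proof}
Suppose that a linear combination $Y$ of tangles in the collar vanishes in the twisted relative skein module of $M-H'$. Then $r_Y(\xi)\in I$ for every $\xi\in V_{\bf p}$. Indeed, the Reynolds projection of $r_Y(f\otimes\xi)$ is $r_Y$ applied to the projection of $f\otimes\xi$. By Lemmas \ref{Theta} and \ref{operator}, this equals $\Theta(Y\cup T)$ for some skein $T$, and $Y\cup T$ is zero in $\cK$.

By definition $I\cO_\hbar\subset\ker\pi$. By Fact \ref{slides}, $\ker\pi$ is the sum of the kernel of the Reynolds projection and the span of the $\Theta(Y)$, where $Y$ is a handle-slide. The first summand is $\operatorname{Lie}(\cG)\,\cO_\hbar$, and $\operatorname{Lie}(\cG)\subset\fh$ lies in $I$. For the second, $\Theta(Y)=r_Y\cdot1$ with $r_Y\in I$. This proves the first statement.

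For the second statement, take a slightly smaller copy of $\tau$ that misses $H'$ and has its edges in the collar. Join its four vertices to marked points of $H'$ by fixed arcs in the four cubes. The three pairs of opposite edges give tangles $Y_{01|23}$, $Y_{02|13}$ and $Y_{03|12}$. Project the tetrahedron to a square with its two diagonals, and use the blackboard framing. The crossing of the diagonals gives the relation
\be\label{quantumpt} Y_{02|13}=(-1)^{\alpha_\tau}\zeta^{\pm1}Y_{01|23}+(-1)^{\beta_\tau}\zeta^{\mp1}Y_{03|12}. \ee
The signs count passages through $W$. The cycle $Y_{02|13}+Y_{01|23}$ bounds the faces $012$ and $123$, and the cycle $Y_{02|13}+Y_{03|12}$ bounds the faces $012$ and $013$.

By Lemma \ref{operator}, the operator of $Y_{ij|kl}$, evaluated on $\xi$, lies in $\cO_{ij}\cO_{kl}\otimes U\hh$. It reduces modulo $\hbar$ to a nonzero constant times $[ij][kl]$. When all $g_e=Id$, these three reductions are the values of $\cF$ modulo $\hbar$ on the three matchings of four points. Those values add up to zero, since $\zeta\equiv-1$. So the three constants are proportional to the coefficients of the Pl\"ucker identity $[01][23]-[02][13]+[03][12]=0$. Hence the element of $I$ given by (\ref{quantumpt}) reduces to a nonzero multiple of $\Pt_\tau(\xi)$.
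\end{proof}

\section{The isomorphism between $K_{\pm\bi e^\hbar}(M)$ and $K^{\ad}_{-e^\hbar}(M)$}\label{iso}

We begin by compactifying $G^E$. Put $\cP_e=\bC+\cO_e$, and let
\[ \cP=\prod_e\cP_e\prod_\tau\cP_\tau\subset\cO. \]
Let $S=\bigoplus_{n\geq0}S_nt^n$ be the integral closure in $\cO[t]$ of the subalgebra generated by $\cP t$. It is the normalization of that subalgebra, so it is finitely generated. The spaces $S_n$ are finite dimensional, increase with $n$, and exhaust $\cO$. They are stable under left and right translations, and hence under $\fh$, $\cG$ and $\cZ$.

The variety $\overline X=\operatorname{Proj}S$ is normal and projective, and contains $G^E$ as a dense open set. It is finite over the closure of $G^E$ in
\be\label{product} \prod_e\mathbb P(\cP_e^*)\times\prod_\tau\mathbb P(\cP_\tau^*). \ee
Let $Z\subset\overline X$ be the set where all the linear forms $\Pt_\tau(\xi)$ on the factors $\mathbb P(\cP_\tau^*)$ vanish. It is stable under $\cG$ and $\cZ$. It is the zero set of the ideal $J\subset S$ generated by the elements $\Pt_\tau(\xi)ht$, where $h$ lies in the product of all the factors of $\cP$ other than $\cP_\tau$.

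\begin{lemma}\label{components}
If $a\in\cZ$ preserves a connected component $Z'$ of $Z$, then $\sigma(a)=0$.
\end{lemma}

\begin{proof}
Fix a nonzero vector $\xi_0\in V$, and put $z_e=\det(\xi_0,g_e\xi_0)$. Let $X^\circ\subset\overline X$ be the open set on which, for every $e$, the homogeneous coordinate $z_e$ of $\mathbb P(\cP_e^*)$ is nonzero.

The coordinates of a point of $\overline X$ in that factor are a scalar $s$ and a matrix of determinant $s^2$. The matrix is therefore nonzero. Each edge has distinct endpoints, so a generic gauge transformation moves the point into $X^\circ$. Thus every $\cG$-orbit meets $X^\circ$. The irreducible components of $Z$ and their intersections are $\cG$-stable. It follows that $Z'\cap X^\circ$ is nonempty and connected.

Near a point of $X^\circ$, the constant $1$ and the entries of $g_e$ are bounded on $G^E$ by a multiple of $|z_e|$. So every function in $\cP_\tau$ is bounded there by a multiple of $\|p_\tau(z)\|$, with $p_\tau$ as in (\ref{ptau}). This means that the homogeneous coordinates $p_0,p_1,p_2$ of $\mathbb P(\cP_\tau^*)$ have no common zero on $X^\circ$. The ratio $|p_0+p_1+p_2|/\|p_\tau\|$ therefore extends continuously to $X^\circ$. It vanishes on $Z\cap X^\circ$, since $p_0+p_1+p_2=\Pt_\tau(\xi_0,\xi_0,\xi_0,\xi_0)$.

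Given $\varepsilon>0$, consider the open subset of $X^\circ$ where all these ratios are less than $\varepsilon$. Let $\mathcal U$ be its connected component containing $Z'\cap X^\circ$. Then $a$ preserves $\mathcal U$. A connected open subset of a normal complex variety stays connected when a proper subvariety is removed. Hence $\mathcal U\cap G^E$ is nonempty and connected. Its image under $(z_e)$ is a connected $a$-stable subset of $\Omega_\varepsilon$. Apply Proposition \ref{CS}.
\end{proof}

\begin{prop}\label{split}
Suppose that $Z$ is the disjoint union of closed subsets $Z_1$ and $Z_2$. Then there is a splitting $\cK=\cK^{(1)}\oplus\cK^{(2)}$ of $\bC\hh$-modules. A cocycle that preserves $Z_1$ and $Z_2$ preserves the summands, and a cocycle that exchanges $Z_1$ and $Z_2$ exchanges the summands.
\end{prop}

\begin{proof}
By Proposition \ref{presentation} it is enough to split the right $\cD$-module $N=\cD/I$ in this way. Let $\cD_n=S_n\otimes U\hh$, and let $N_n$ be its image in $N$. Then $\widetilde N=\bigoplus N_nt^n$ is a cyclic graded right module over $\widetilde\cD=\bigoplus\cD_nt^n$, and $S$ is a subring of $\widetilde\cD$. Put $Q_k=\widetilde N/\hbar^k\widetilde N$.

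For a homogeneous ideal $\mathfrak a\subset S$, let $\Gamma_{\mathfrak a}(Q_k)$ be the set of elements killed by a power of $\mathfrak a$. It is a $\widetilde\cD$-submodule, because $\eta\,\mathfrak a^{p+1}\subset\mathfrak a^{p+1}\eta+\mathfrak a^p$ for $\eta\in\fh$.

\smallskip
{\em Support.} Take the element of $I$ that lifts $\Pt_\tau(\xi)$ in Proposition \ref{presentation}, and multiply it on the right by $h$, as in the definition of $J$. The product lies in $I\cap\cD_1$ and is congruent to $\Pt_\tau(\xi)h$ modulo $\hbar\cD_1$. So $J$ kills the generator of $Q_1$, and $\Gamma_J(Q_1)=Q_1$. Each $\hbar^k\widetilde N/\hbar^{k+1}\widetilde N$ is a quotient of $Q_1$. Therefore
\be\label{support} \Gamma_J(Q_k)=Q_k\quad\text{for all }k. \ee

\smallskip
{\em A uniform bound.} Let $S_+$ be the ideal of elements of positive degree. Filter each $\hbar^k\widetilde N/\hbar^{k+1}\widetilde N$ by the images of the spaces $\hbar^kS\otimes U_{\le j}$, where $U_{\le j}$ is the Poincar\'e--Birkhoff--Witt filtration. This is an exhaustive filtration by graded $S$-submodules.

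The direct sum over $j$ and $k$ of the successive quotients is a cyclic graded module over the commutative Noetherian ring $S\otimes\operatorname{Sym}(\fh)[\hbar]$, where $\fh$ and $\hbar$ have degree zero. By Serre's vanishing theorem, its local cohomology with supports in $S_+$ is zero in all degrees $n\ge n_0$, for some $n_0$; see \cite{BS}. The same bound holds for each direct summand. Passing to extensions and direct limits, we obtain
\be\label{vanish} H^0_{S_+}(Q_k)_n=H^1_{S_+}(Q_k)_n=0\quad\text{for all }k\text{ and all }n\ge n_0. \ee

\smallskip
{\em The splitting.} Let $J_1,J_2\subset S_+$ be the homogeneous radical ideals of $Z_1,Z_2$. Then $J_1+J_2$ has radical $S_+$, and $J_1\cap J_2$ is the radical of $J$. By (\ref{support}), the Mayer--Vietoris sequence for local cohomology begins
\[ 0\to H^0_{S_+}(Q_k)\to\Gamma_{J_1}(Q_k)\oplus\Gamma_{J_2}(Q_k)\to Q_k\to H^1_{S_+}(Q_k). \]
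By (\ref{vanish}), for $n\ge n_0$ and every $k$,
\[ N_n/\hbar^kN_n=\Gamma_{J_1}(Q_k)_n\oplus\Gamma_{J_2}(Q_k)_n. \]
These splittings are compatible as $k$ varies.

The module $N_n$ is finitely generated over the complete Noetherian ring $U\hh$, so it is $\hbar$-adically complete and separated. Taking the limit over $k$ gives $N_n=N_n^{(1)}\oplus N_n^{(2)}$. Here $N_n^{(j)}$ consists of the elements whose image in every $Q_k$ is killed by a power of $J_j$. Since the $\Gamma_{J_j}(Q_k)$ are submodules, $N_n^{(j)}\cD_m\subset N_{n+m}^{(j)}$. In particular $N_n^{(j)}\subset N^{(j)}_{n+1}$.

The unions over $n$ split $N$ as a right $\cD$-module. The description of the summands in terms of $J_1$ and $J_2$ gives the statement about cocycles.
\end{proof}

\begin{theorem}\label{shift}
For every closed oriented three-manifold and all $x$ and $w$, there is an isomorphism of $\bC\hh$-modules
\[ K^{x,w}_{-e^\hbar}(M)\cong K^{x+w+c,\,w}_{-e^\hbar}(M). \]
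\end{theorem}

\begin{proof}
The group $\cZ$ permutes the connected components of $Z$. By Lemma \ref{components}, all stabilizers lie in $\ker\sigma$. Choose one component in each orbit. Let $Z_1$ be the union of their translates by cocycles with $\sigma=0$, and $Z_2$ the union of their translates by cocycles with $\sigma=1$. Then $Z$ is the disjoint union of $Z_1$ and $Z_2$.

Let $\mathsf T$ be the involution of $\cK$ that is $+1$ on $\cK^{(1)}$ and $-1$ on $\cK^{(2)}$. By Proposition \ref{split},
\[ a\,\mathsf T=(-1)^{a(w+c)}\,\mathsf T\,a\qquad\text{for all }a\in\cZ. \]
So $\mathsf T$ exchanges the parts of degree $x$ and $x+w+c$.
\end{proof}

Note that $\mathsf T$ depends on choices, and that closedness of $M$ was used in (\ref{NZ}).

\begin{theorem}\label{main}
For every closed oriented three-manifold $M$ there is an isomorphism of $\bC\hh$-modules
\[ K_{\pm\bi e^\hbar}(M)\cong K^{\ad}_{-e^\hbar}(M). \]
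At $\hbar=0$ it identifies $K^x_{\pm\bi}(M)$ with $\cX_{x+c}(M)$ for every $x$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{twist} with $\zeta=-e^\hbar$ and the square root $\mp\bi$, and then Theorem \ref{shift}. This gives
\[ K^{x,0}_{\pm\bi e^\hbar}(M)\cong K^{x,\,x+c}_{-e^\hbar}(M)\cong K^{0,\,x+c}_{-e^\hbar}(M). \]
Summing over $x$ and using Proposition \ref{adjoint} proves the first statement. Setting $\hbar=0$ and using Proposition \ref{classical} proves the second.
\end{proof}

\subsection{Langlands duality}

We now pass to a generic value of the parameter.

\begin{theorem}\label{langlands}
Let $M$ be a closed oriented three-manifold. Let $\zeta$ be an element of a field of characteristic zero that is transcendental over $\mathbb Q$. Then
\[ \dim K_\zeta^{x,w}(M)=\dim K_\zeta^{w,x}(M) \]
for all $x$ and $w$, and $\dim K_\zeta(M)=\dim K^{\ad}_\zeta(M)$.
\end{theorem}

\begin{proof}
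By base change from $\mathbb Q(\zeta)$, the dimension $d(x,w)$ of $K^{x,w}_\zeta(M)$ is the same for every such field and every such $\zeta$. The elements $-e^\hbar$ and $\pm\bi e^\hbar$ of $\bC((\hbar))$ are transcendental. Theorems \ref{twist} and \ref{shift} therefore give
\[ d(x,w)=d(x,w+x+c),\qquad d(x,w)=d(x+w+c,w). \]
Apply the second identity, then the first, then the second again:
\[ d(x,w)=d(x+w+c,w)=d(x+w+c,x)=d(w,x). \]
Finally $\dim K_\zeta(M)=\sum_xd(x,0)=\sum_xd(0,x)$, and the last sum is $\dim K_\zeta^{\ad}(M)$ by Proposition \ref{adjoint}.
\end{proof}

The common dimension of $K_\zeta(M)$ and $K_\zeta^{\ad}(M)$ is finite by \cite{GJS}, although the proof does not use this.

\subsection{A counterexample}

The class $c$ cannot be removed from Corollary \ref{algebra}, even if one asks only for an isomorphism of vector spaces. The following example is implicit in \cite{BD,De}.

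Let $M=\mathbb{RP}^3\#\mathbb{RP}^3$, so that $\pi_1(M)=\bZ_2*\bZ_2$. The $G$-representation scheme consists of four reduced points, which $H^1(M;\bZ_2)$ permutes transitively. Hence $K^0_{-1}(M)=\cX_0(M)=\bC$.

The class $c$ is nonzero on both projective planes. So the $\PG$-representations with obstruction class $c$ are those that send both generators to elements of order two. The square of the trace of the product of the generators is a nonconstant function on this connected set of representations. Therefore $K^0_{\pm\bi}(M)\cong\cX_c(M)$ is infinite dimensional, and is not isomorphic to $K^0_{-1}(M)$.

\begin{thebibliography}{BCR}

\bibitem[BD]{BD} G. Belletti and R. Detcherry, {\em On torsion in the Kauffman bracket skein module of $3$-manifolds}, arXiv:2406.17454.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real algebraic geometry}, Springer, 1998.

\bibitem[BrD]{BrD} P. Braam and S. Donaldson, {\em Floer's work on instanton homology, knots and surgery}, in The Floer memorial volume, Birkh\"auser, 1995.

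\bibitem[BS]{BS} M. Brodmann and R. Sharp, {\em Local cohomology}, second edition, Cambridge University Press, 2013.

\bibitem[Bu]{Bu} D. Bullock, {\em Rings of $SL_2(\bC)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. {\bf 72} (1997).

\bibitem[BFK]{BFK} D. Bullock, C. Frohman and J. Kania-Bartoszynska, {\em Topological interpretations of lattice gauge field theory}, Comm. Math. Phys. {\bf 198} (1998).

\bibitem[De]{De} R. Detcherry, {\em Kauffman bracket skein modules at fourth roots of unity and $PSL_2(\bC)$-character varieties}, arXiv:2612.22275.

\bibitem[Dr]{Dr} V. Drinfeld, {\em Quasi-Hopf algebras}, Leningrad Math. J. {\bf 1} (1990).

\bibitem[FKL]{FKL} C. Frohman, J. Kania-Bartoszynska and T. L\^e, {\em Skein algebras of three-manifolds at $4$th roots of unity}, arXiv:2212.04558.

\bibitem[GTZ]{GTZ} S. Garoufalidis, D. Thurston and C. Zickert, {\em The complex volume of $SL(n,\bC)$-representations of $3$-manifolds}, Duke Math. J. {\bf 164} (2015).

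\bibitem[GJS]{GJS} S. Gunningham, D. Jordan and P. Safronov, {\em The finiteness conjecture for skein modules}, Invent. Math. {\bf 232} (2023).

\bibitem[GS]{GS} S. Gunningham and P. Safronov, {\em Skein modules via perverse sheaves}, arXiv:2612.40928.

\bibitem[HP]{HP} J. Hoste and J. Przytycki, {\em The $(2,\infty)$-skein module of lens spaces; a generalization of the Jones polynomial}, J. Knot Theory Ramifications {\bf 2} (1993).

\bibitem[Jo]{Jo} D. Jordan, {\em Langlands duality for skein modules of $3$-manifolds}, arXiv:2302.14734.

\bibitem[Ka]{Ka} C. Kassel, {\em Quantum groups}, Springer, 1995.

\bibitem[LS]{LS} D. Li-Bland and P. \v Severa, {\em On deformation quantization of Poisson--Lie groups and moduli spaces of flat connections}, Int. Math. Res. Not. (2015).

\bibitem[Ma]{Ma} J. March\'e, {\em The Kauffman skein algebra of a surface at $\sqrt{-1}$}, Math. Ann. {\bf 351} (2011).

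\bibitem[NZ]{NZ} W. Neumann and D. Zagier, {\em Volumes of hyperbolic three-manifolds}, Topology {\bf 24} (1985).

\bibitem[Pr]{Pr} C. Procesi, {\em The invariant theory of $n\times n$ matrices}, Adv. Math. {\bf 19} (1976).

\bibitem[PS]{PS} J. Przytycki and A. Sikora, {\em On skein algebras and $Sl_2(\bC)$-character varieties}, Topology {\bf 39} (2000).

\bibitem[Si]{Si} A. Sikora, {\em Skein modules at the $4$th roots of unity}, J. Knot Theory Ramifications {\bf 13} (2004).

\bibitem[Wa]{Wa} K. Walker, {\em TQFTs}, notes, 2006.

\end{thebibliography}

\end{document}
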